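# Large-data global regularity in planar nonlinear thermoelasticity, and removal of the temperature defect in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the basic thermodynamically consistent model of nonlinear thermoelasticity, with no viscosity and with constant heat capacity and conductivity. In two dimensions, with periodic or slip boundary conditions, we prove that regular data of arbitrary size generate a unique global regular solution. Its temperature and longitudinal displacement converge exponentially to equilibrium. Large-data regularity was previously known only in one dimension. In three dimensions we construct global finite-energy weak solutions whose temperature has no singular part, which answers a question of Cieślak, Muha and Trifunović.

## 1. Introduction

The displacement $u$ and the absolute temperature $\theta>0$ of an elastic body $\Omega$ satisfy

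$$
u_{tt}-\Delta u=-\mu\nabla\theta,\qquad \theta_t-\Delta\theta=-\mu\,\theta\operatorname{div}u_t,\qquad (u,u_t,\theta)|_{t=0}=(u_0,u_1,\theta_0), \tag{1.1}
$$

where $\mu>0$. See [CMT] for the derivation.

### Previous results

* **One dimension.** Bies and Cieślak proved global regularity for large data [BC1] and convergence to equilibrium [BC2]. Winkler treated rough data [W]. Bies and Fuest treated nonlinear constitutive laws [BF].
* **Regular solutions in dimensions two and three.** On tori, Bies, Cieślak, Fuest, Lankeit, Muha and Trifunović [B+] proved local existence for large data. They proved global existence and convergence when $\|\nabla u_1\|_2^2+\|\Delta u_0\|_2^2+\|\nabla\sqrt{\theta_0}\|_2^2$ is *small*. Bies [B] extended the small-data theory to convex domains with the slip conditions (1.2) below.
* **Large data in dimensions two and three.** Cieślak, Muha and Trifunović [CMT] constructed global weak solutions for a clamped body. Their temperature is a measure $e^\tau dx+f$, where $\tau$ is the thermal entropy. The singular defect $f$ enters the momentum equation as an undetermined stress. They call it "an interesting and important problem" to obtain the uniform integrability that would remove $f$ [CMT, Remark 1.1(2)].

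To my knowledge, large-data global regularity was open in every dimension $d\ge2$, and the question about $f$ was also open in these dimensions.

### New results

In the first theorem, $\Omega$ is either a flat two-dimensional torus or a smooth bounded planar domain, not necessarily convex, with the boundary conditions

$$
u\cdot n=0,\qquad \operatorname{curl}u=0,\qquad \partial_n\theta=0. \tag{1.2}
$$

Set

$$X_1=\{w\in H^1:w\cdot n|_{\partial\Omega}=0\},\qquad X_2=\{w\in H^2\cap X_1:\operatorname{curl}w|_{\partial\Omega}=0\},$$

and $H^2_\nu=\{f\in H^2:\partial_nf|_{\partial\Omega}=0\}$. On the torus the boundary conditions are void. Let $\Pi$ be the $L^2$-orthogonal projection onto gradients.

**Theorem A.** *Let $u_0\in X_2$, $u_1\in X_1$ and $\theta_0\in H^1$, with $\operatorname{ess\,inf}\theta_0>0$. Then (1.1) has a unique global solution*

$$
(u,u_t,\theta)\in C([0,\infty);X_2\times X_1\times H^1),\qquad \theta\in L^2_{\rm loc}([0,\infty);H^2_\nu)\cap H^1_{\rm loc}([0,\infty);L^2).
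$$

*There are constants $c,C>0$ such that the following hold.*

1. *For all $t\geq0$, $\|\Pi u\|_{H^2}+\|\Pi u_t\|_{H^1}+\|\theta\|_{H^1}\le C$ and $\theta\ge c$. For $t\ge1$, also $\theta\le C$.*
2. *With $\theta_\infty=|\Omega|^{-1}\int_\Omega\big(\theta_0+\frac12|\Pi u_1|^2+\frac12(\operatorname{div}u_0)^2\big)$,*
$$\|\Pi u\|_{H^1}+\|\Pi u_t\|_2+\|\theta-\theta_\infty\|_2\le Ce^{-ct}.$$
3. *On the torus, $C^\infty$ data give a $C^\infty$ solution.*

The transverse part $u-\Pi u$ solves the free wave equation and in general does not decay.

The second theorem is in the setting of [CMT].

**Theorem B.** *Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, let $T>0$, and put $Q=(0,T)\times\Omega$. Let $u_0\in H_0^1$, $u_1\in L^2$ and $\theta_0,\log\theta_0\in L^1$. Then there exist $u$, with $u(0)=u_0$, and a function $\theta>0$ such that*

$$u\in L^\infty_tH^1_0\cap W^{1,\infty}_tL^2,\qquad \theta\in L^\infty_tL^1,\qquad \tau:=\log\theta\in L^\infty_tL^1\cap L^2_tH^1,$$

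*and*

$$
\int_Q\big(u_t\cdot w_t-\nabla u:\nabla w+\mu\theta\operatorname{div}w\big)=-\int_\Omega u_1\cdot w(0), \tag{1.3}
$$

$$
\int_Q\big(\tau\zeta_t+(\mu u_t-\nabla\tau)\cdot\nabla\zeta+|\nabla\tau|^2\zeta\big)\le-\int_\Omega\zeta(0)\log\theta_0, \tag{1.4}
$$

$$
\int_\Omega\big(\theta+\tfrac12|u_t|^2+\tfrac12|\nabla u|^2\big)(t)\le\int_\Omega\big(\theta_0+\tfrac12|u_1|^2+\tfrac12|\nabla u_0|^2\big). \tag{1.5}
$$

*These hold for all $w\in C_c^\infty([0,T)\times\Omega)$, all $0\le\zeta\in C_c^\infty([0,T)\times\overline\Omega)$ and almost all $t$. Moreover, $\theta(\log_+\theta)^{1/3}\in L^1_{\rm loc}(Q)$.*

By the Riesz theorem, (1.4) is an entropy balance with a production measure $\sigma\ge|\nabla\tau|^2$. So these are weak solutions in the sense of [CMT, Definition 1.1] **with $f=0$**.

I do not prove large-data regularity in three dimensions or for a clamped planar body. In Theorem B the entropy and energy relations remain inequalities, as in [CMT].

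### Method

If $\Delta u$ is dropped, (1.1) is invariant under $(u_t,\theta)\mapsto(\ell u_t,\ell^2\theta)(\ell^2t,\ell x)$. The energy is invariant exactly when $d=2$, so the planar problem is energy-critical. The proof of Theorem A has three main ingredients.

* An identity with the weight $\exp(-\int_t^b\theta)$ limits the number of scales at which heat can concentrate (Lemma 4).
* The Schrödinger operator $-\Delta+\operatorname{div}u_t+2\theta$ (for $\mu=1$) obeys an almost-monotonicity formula (Lemma 5).
* The resulting nonnegative form satisfies a Gagliardo–Nirenberg inequality, although its potential is not small (Lemma 6).

Theorem B follows by testing the entropy inequality with a decreasing function of the velocity potential.

The variable $\operatorname{div}u_t+\theta$, the exponential weight and the use of a velocity potential are inspired by compressible fluid theory: the effective flux, the Kazhikhov–Shelukhin formula and the pressure estimates of [KS, L, FN].

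Replacing $(u,\theta)$ by $(\mu u,\mu^2\theta)$, **we assume $\mu=1$ from now on.**

## 2. Preliminaries for Theorem A

We write $\|\cdot\|$ for the $L^2(\Omega)$ norm and $\bar f$ for the mean of $f$. Unmarked integrals are over $\Omega$. On scalars, $\Delta:H^1\to(H^1)'$ is the Neumann or periodic Laplacian. Constants in $\lesssim$ depend only on $\Omega$, the data and any indicated parameters.

We use the following standard two-dimensional estimates:

$$
\|f-\bar f\|_{H^2}\lesssim\|\Delta f\|\quad(f\in H^2_\nu),\qquad \|e^{t\Delta}f\|_\infty\lesssim t^{-1/r}\|f\|_r\quad(0<t\le1), \tag{2.1}
$$

$$
\|f\|^2\lesssim\|f\|_1\|f\|_{H^1},\qquad \|f\|_\infty^2\lesssim\|f\|\,\|f\|_{H^2}, \tag{2.2}
$$

$$
\|f\|_r\le C_\Omega\sqrt r\,\|f\|^{2/r}\|f\|_{H^1}^{1-2/r}\qquad(2\le r<\infty). \tag{2.3}
$$

For the dependence on $r$ in (2.3), see [O]; the inequality transfers to $\Omega$ by extension. If $\|f\|_{H^1}\le K$ and $K\ge1$, then

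$$
\|f\|_\infty\lesssim K\sqrt{\log(2+\|f\|_{H^2})}, \tag{2.4}
$$

$$
\int f^2e^{a|f|}\le C(a,K)\|f\|^2\qquad(a>0). \tag{2.5}
$$

Estimate (2.4) is the Brezis–Gallouët inequality [BG]. The Trudinger-type estimate (2.5) follows from (2.3) by expanding the exponential.

**Lemma 1.** *There is a unique maximal solution on an interval $[0,T_{\max})$ with the regularity stated in Theorem A. If $T_{\max}<\infty$, its $X_2\times X_1\times H^1$ norm is unbounded. On compact time intervals, $\theta$ is bounded away from zero, and it is bounded above if $\theta_0\in L^\infty$.*

*Proof.* The vector Laplacian with domain $X_2$ is self-adjoint and has form domain $X_1$. It is the Hodge Laplacian with absolute boundary conditions [T, Chapter 5, §9].

On $[0,T]$, $T\le 1$, let $\mathcal P=L^2_tH^2_\nu\cap H^1_tL^2\cap C_tH^1$. For $q\in C_tL^2$, (2.2) gives

$$\|\theta q\|_{L^2_tL^2}\lesssim T^{1/4}\|q\|_{C_tL^2}\|\theta\|_{\mathcal P}.$$

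So for $q$ in a fixed ball and small $T$, the problem $\theta_t-\Delta\theta=-\theta q$, $\theta(0)=\theta_0$, has a unique solution in $\mathcal P$. This solution is Lipschitz in $q$.

Since $\|\nabla\theta\|_{L^1_tX_1}\lesssim T^{1/2}\|\theta\|_{\mathcal P}$, the wave equation with force $-\nabla\theta$ gives $(u,u_t)\in C_t(X_2\times X_1)$. The map $q\mapsto\operatorname{div}u_t$ is then a contraction of a suitable ball, for a time depending only on the norm of the data. This proves existence, uniqueness and the continuation criterion.

Testing with the negative part of $\theta$ gives $\theta\ge0$. For $\eta>0$ we have $(\partial_t-\Delta)\log(\theta+\eta)\ge-|q|$, so (2.1) gives a lower bound independent of $\eta$. The upper bound follows from Duhamel's formula and (2.1), since $\theta q\in L^\infty_tL^{3/2}$. ∎

Since $\theta(t)\in H^2$ for almost every $t$, we may restart at such a time $t<1$. **We therefore assume $\theta_0\in L^\infty$.** This does not change $\theta_\infty$, by (2.7) below.

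Put

$$p=\operatorname{div}u,\qquad q=p_t,\qquad \tau=\log\theta,\qquad v=\Pi u_t=\nabla\phi,$$

where $\phi\in H^2_\nu$, $\Delta\phi=q$ and $\bar\phi=0$. Note that $\bar p=\bar q=0$. Testing the wave equation with gradients, and dividing the heat equation by $\theta$, gives

$$
\phi_t=p-\theta+\bar\theta,\qquad q_t=\Delta(p-\theta),\qquad \tau_t=\Delta\tau+|\nabla\tau|^2-q. \tag{2.6}
$$

Consequently

$$
\int\big(\theta+\tfrac12|v|^2+\tfrac12p^2\big)=|\Omega|\theta_\infty,\qquad \frac d{dt}\int\tau=\|\nabla\tau\|^2. \tag{2.7}
$$

**Lemma 2.** *Uniformly for $t<T_{\max}$,*

$$
\|\theta\|_1+\|\tau\|_1+\|p\|+\|\phi\|_{H^1}\lesssim1, \tag{2.8}
$$

$$
\tau\ge\phi-C,\qquad \|\theta(t)\|_\infty\lesssim1+\sup_{s\le t}\|q(s)\|^2. \tag{2.9}
$$

*Proof.* Estimate (2.8) follows from (2.7) and $\tau_+\le\theta$.

By (2.6),

$$(\partial_t-\Delta)(\tau-\phi)=|\nabla\tau|^2+\theta-\bar\theta-p\ge-\bar\theta-p.$$

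The right side is bounded in $L^2$. The function $\tau-\phi$ is bounded in $L^1$ and is initially bounded below. Duhamel's formula from time $\max(t-1,0)$ and (2.1) give $\tau-\phi\ge-C$.

Let $M=\sup_{s\le t}\|\theta(s)\|_\infty$ and $R=1+\sup_{s\le t}\|q(s)\|$. For $0<h\le1$, Duhamel's formula from time $\max(s-h,0)$ gives

$$M\le\|\theta_0\|_\infty+Ch^{-1}+Ch^{1/2}RM.$$

Take $h$ to be a small multiple of $R^{-2}$. ∎

Now set $z=q+\theta$. The term $\Delta\theta$ cancels in the equation for $z$:

$$
p_t=z-\theta,\qquad z_t=\Delta p-\theta q=\Delta p+\theta^2-\theta z. \tag{2.10}
$$

Define

$$Y=\|\theta\|^2,\qquad Z=\int\theta^3,\qquad D=\int\theta q^2,\qquad E=\|z\|^2+\|\nabla p\|^2+Y.$$

The wave system (2.10) has forcing $(-\theta,-\theta q)\in L^1_t(H^1\times L^2)$, so its energy identity is valid. Adding the $L^2$ identity for $\theta$ gives

$$\tfrac12E'+\|\nabla\theta\|^2+D=-2\int\theta^2q-\int\nabla p\cdot\nabla\theta .$$

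Therefore

$$
E'+2\|\nabla\theta\|^2+D\le4Z+2\sqrt E\,\|\nabla\theta\|. \tag{2.11}
$$

## 3. The a priori bound

**Proposition 3.** $\sup_{t<T_{\max}}E(t)<\infty$.

Suppose not. Fix $t_*\in(0,1]$ with $3t_*<T_{\max}$. There are times $T\in(3t_*,T_{\max})$ for which

$$N:=E(T)=\max_{[0,T]}E$$

is arbitrarily large. Throughout this section $N$ is sufficiently large, and **all constants are independent of $N$ and $T$.**

On $[0,T]$, Lemma 2 and (2.4) give

$$
\|q\|+\|\nabla p\|+\|v\|_{H^1}\lesssim N^{1/2},\qquad e^{-C\sqrt{\log N}}\le\theta\le CN. \tag{3.1}
$$

In particular $|\tau|\lesssim\log N$. We fix

$$\lambda=N^{0.55},\qquad\varepsilon=N^{-0.02}.$$

### 3.1. A weighted space-time estimate

For an interval $I=[a,b]\subset[0,T]$ and $t\in I$, put

$$U(t,x)=\int_t^b\theta(s,x)\,ds\ \ge 0,\qquad J(t)=\int\theta^2e^{-U}.$$

**Lemma 4.** *Assume one of the following:*

* *(a) $|I|\le N^{-1/2}$;*
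* *(b) $|I|\le N^{-0.4}$, $\sup_IY\le N^{0.7}$ and $\int_ID\,dt\le N^{0.7}$.*

*Then*

$$
\sup_I\|U\|_{H^1}\lesssim1,\qquad\int_IJ\,dt\lesssim1. \tag{3.2}
$$

*Moreover, for $0<\gamma<1/3$ and $t\in I$,*

$$
Y\lesssim_\gamma J+J^{1-3\gamma}\big((b-t)Z^2\big)^\gamma. \tag{3.3}
$$

*Proof.* We have $\|U(t)\|_1\lesssim b-t$, and (2.6) gives

$$
\nabla U(t)=v(t)-v(b)+\int_t^b\nabla p\,ds. \tag{3.4}
$$

Let $G_1=\sup_I\|\nabla U\|$. By (2.10),

$$\partial_t(ze^{-U})=e^{-U}(\Delta p+\theta^2).$$

This can be integrated over $I\times\Omega$, because $z\in H^1(I;(H^1)')$ and $e^{-U}\in W^{1,\infty}(I;H^1)$. The endpoint terms satisfy

$$\int z(b)=\int\theta(b)\lesssim1,\qquad -\int z(a)e^{-U(a)}\le\int v(a)\cdot\nabla e^{-U(a)}\lesssim G_1 .$$

Hence

$$
\int_IJ\,dt\le C(1+G_1)+\int_I\!\int\nabla p\cdot\nabla e^{-U}. \tag{3.5}
$$

In case (a), $\int_I\|\nabla p\|\,dt\le1$. So (3.2) follows from (3.4) and (3.5).

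In case (b), let $G_2=\sup_I\|\Delta U\|$. The heat equation gives

$$\Delta U(t)=\theta(b)-\theta(t)+\int_t^b\theta q\,ds .$$

By (3.1), $G_2\lesssim N^{3/2}$. So (2.4) yields $\|U\|_\infty\lesssim(1+G_1)\sqrt{\log N}$. Since $|\int_t^b\theta q\,ds|^2\le U\int_t^b\theta q^2\,ds$, we obtain

$$G_2\lesssim N^{0.35}(\log N)^{1/4}(1+G_1)^{1/2},\qquad\text{and hence}\qquad |I|G_2\lesssim(1+G_1)^{1/2}.$$

Multiply (3.4) by $\nabla U(t)$, integrate the last term by parts, and use $\|p\|\lesssim1$. This gives $G_1^2\lesssim G_1+|I|G_2$. Thus $G_1\lesssim1$ and $|I|G_2\lesssim1$. Finally,

$$\int\nabla p\cdot\nabla e^{-U}=\int pe^{-U}\big(\Delta U-|\nabla U|^2\big)\lesssim G_2+\|\nabla U\|_4^2\lesssim(1+G_1)G_2 .$$

So (3.5) proves (3.2) in this case too.

It remains to prove (3.3). The set $\{U\le1\}$ contributes at most $eJ$ to $Y$. With $k=(1-3\gamma)/\gamma$, Hölder's inequality gives

$$\int_{\{U>1\}}\theta^2\le J^{1-3\gamma}Z^{2\gamma}\Big(\int U^2e^{kU}\Big)^\gamma .$$

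By (2.5) and (2.2), the last integral is $\lesssim_\gamma\|U\|^2\lesssim\|U\|_1\lesssim b-t$. ∎

### 3.2. An almost monotone Schrödinger operator

Define

$$A_t(f)=\int|\nabla f|^2+(q+2\theta)(t)\,f^2,\qquad B_t(f)=A_t(f)+\varepsilon\|\nabla f\|^2+\lambda\|f\|^2 .$$

The bound $\|q\|\lesssim N^{1/2}$ alone would allow $A_t$ to have an eigenvalue of order $-N$. The evolution rules this out.

**Lemma 5.** *For every $b\in[t_*,T]$, the form $B_b$ is nonnegative on $H^1$.*

*Proof.* Put $V=q+2\theta$. Let $-\Lambda$ be the lowest eigenvalue of $-(1+\varepsilon)\Delta+V(b)$, with eigenfunction $\xi\in H^2_\nu$, $\|\xi\|=1$. It suffices to prove $B_b(\xi)\ge0$, and we may assume $\Lambda>0$.

Testing the eigenvalue equation with $-\Delta\xi$ gives

$$\|\Delta\xi\|\le\|V(b)\|\,\|\xi\|_\infty\lesssim N^{1/2}\|\xi\|_{H^2}^{1/2}.$$

Hence $\|\xi\|_{H^2}\lesssim N$. By (2.4), $\|\xi\|_\infty\lesssim\sqrt{\log N}\,\|\xi\|_{H^1}$.

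Let $\delta=N^{-0.54}$ and $I=[b-\delta,b]$. Put $g(t)=\xi e^{-U(t)}$, so that $g_t=\theta g$ and $g(b)=\xi$. Both $g$ and $g^2$ belong to $W^{1,\infty}(I;H^1)$. By Lemma 4(a),

$$
\|\nabla(g^2)\|\le2\|\xi\|_\infty\|\nabla\xi\|+2\|\xi\|_\infty^2\|\nabla U\|\lesssim\log N\,\|\xi\|_{H^1}^2. \tag{3.6}
$$

In $L^2(I;(H^1)')$ we have $V_t=\Delta p+\Delta\theta-2\theta q$. Therefore

$$
\begin{aligned}
\frac d{dt}\int|\nabla g|^2&=2\int\theta|\nabla g|^2+\int\nabla\theta\cdot\nabla(g^2),\\
\frac d{dt}\int Vg^2&=-\int\nabla(p+\theta)\cdot\nabla(g^2)-2\int\theta qg^2+2\int\theta(q+2\theta)g^2 .
\end{aligned}
$$

When we add these, the terms containing $\nabla\theta$ cancel, and so do those containing $q$:

$$
\boxed{\ \frac d{dt}A_t(g)=2\int\theta|\nabla g|^2+4\int\theta^2g^2-\int\nabla p\cdot\nabla(g^2).\ } \tag{3.7}
$$

By (3.6) and $\delta N^{1/2}=N^{-0.04}$, it follows that

$$
A_b(\xi)\ge A_t(g(t))-CN^{-0.04}\log N\,\|\xi\|_{H^1}^2\qquad(t\in I). \tag{3.8}
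$$

Next, insert $q=\Delta\theta/\theta-\tau_t$ into $A_t$ and integrate by parts, as in Picone's identity. For almost every $t$,

$$
A_t(g)=\int|\nabla g-g\nabla\tau|^2+\int(2\theta-\tau_t)g^2\ge-\int\tau_tg^2. \tag{3.9}
$$

Let $m$ be the infimum of $\tau$ on $I\times\Omega$. Since $g^2$ is nondecreasing in time, for almost every $x$ we have

$$\int_I\tau_tg^2\,dt=\big[(\tau-m)g^2\big]_{b-\delta}^b-\int_I(\tau-m)(g^2)_t\,dt\le(\tau(b)-m)\xi^2\le C\xi^2\log N .$$

Averaging (3.8) over $I$ and using (3.9), we get

$$A_b(\xi)\ge-CN^{0.54}\log N\,\|\xi\|^2-CN^{-0.04}\log N\,\|\xi\|_{H^1}^2 .$$

For large $N$, the right side is at least $-\lambda\|\xi\|^2-\varepsilon\|\nabla\xi\|^2$. ∎

### 3.3. Nonnegativity implies coercivity

**Lemma 6.** *For $t\in[t_*,T]$, $f\in H^1$ and $2\le r<\infty$,*

$$
\int|f|^r\lesssim_r\big(B_t(f)+\lambda\|f\|^2\big)^{r/2-1}\|f\|^2. \tag{3.10}
$$

*Proof.* Write $B=B_t$. Assume $f\ne0$, and put $\kappa=(B(f)+\lambda\|f\|^2)^{1/2}>0$.

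Choose smooth functions $\chi_j$ with $\sum\chi_j^2=1$ on $\Omega$ and $|\nabla\chi_j|\lesssim\lambda^{1/2}$, supported in discs $O_j$ of radius $\lambda^{-1/2}$ with bounded overlap. For $f_j=\chi_jf$, the IMS localization identity reads

$$\sum_jB(f_j)=B(f)+(1+\varepsilon)\int f^2\sum_j|\nabla\chi_j|^2\lesssim\kappa^2 .$$

Each summand on the left is nonnegative by Lemma 5. Hence $B(f_j)\lesssim\kappa^2$.

Choose cutoffs $0\le\omega_j\le1$ that equal $1$ on $O_j$, are supported in the doubled disc, and satisfy $|\nabla\omega_j|\lesssim\lambda^{1/2}$. Because the dimension is two,

$$\|\nabla\omega_j\|^2+\lambda\|\omega_j\|^2\lesssim1.$$

Also $\int q\omega_j^2=-\int v\cdot\nabla(\omega_j^2)\lesssim1$ and $\int\theta\omega_j^2\lesssim1$. Thus $B(\omega_j)\lesssim1$.

We now use the convexity inequality for gradients [LL, Theorem 7.8], keeping its remainder. Set

$$F_j=(f_j^2+\kappa^2\omega_j^2)^{1/2},\qquad w_j=\operatorname{arsinh}(f_j/\kappa).$$

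Both functions lie in $H^1$. On $O_j$ we have $\omega_j=1$, and outside $O_j$ we have $f_j=0$. In both regions, direct computation gives

$$|\nabla F_j|^2=|\nabla f_j|^2+\kappa^2|\nabla\omega_j|^2-\kappa^2|\nabla w_j|^2 .$$

Consequently

$$0\le B(F_j)=B(f_j)+\kappa^2B(\omega_j)-(1+\varepsilon)\kappa^2\|\nabla w_j\|^2 ,$$

so $\|\nabla w_j\|\lesssim1$. Also $\|w_j\|\le\|f_j\|/\kappa\le1$. Since $|\sinh w|^r\le w^2e^{2r|w|}$, inequality (2.5) gives

$$\int|f_j|^r\lesssim_r\kappa^r\|w_j\|^2\le\kappa^{r-2}\|f_j\|^2 .$$

Summing over $j$ and using bounded overlap proves (3.10). ∎

We apply the lemma to $f=\theta(t)$. Set

$$S=B_t(\theta)+\lambda Y=(1+\varepsilon)\|\nabla\theta\|^2+\int q\theta^2+2Z+2\lambda Y .$$

On $[t_*,T]$ we obtain

$$
\lambda Y\le S,\qquad Z\lesssim S^{1/2}Y,\qquad\|\theta\|_{200}\lesssim S^{1/2}. \tag{3.11}
$$

By (2.3), $\|v\|_{200/99}\lesssim\|v\|_{H^1}^{1/100}\lesssim N^{0.005}$. Therefore

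$$\|\nabla\theta\|^2\le S-\int q\theta^2=S+2\int\theta v\cdot\nabla\theta\le S+CN^{0.005}S^{1/2}\|\nabla\theta\| ,$$

which gives

$$
\|\nabla\theta\|^2\lesssim N^{0.01}S. \tag{3.12}
$$

The heat equation yields

$$Y'=-2\|\nabla\theta\|^2-2\int q\theta^2=-2S+2\varepsilon\|\nabla\theta\|^2+4Z+4\lambda Y .$$

By (3.12), $2\varepsilon\|\nabla\theta\|^2\le S/2$ for large $N$. By (3.11), $4Z\le S/2+CY^2$. We conclude that

$$
Y'+S\le4\lambda Y+CY^2\qquad\text{a.e. on }[t_*,T]. \tag{3.13}
$$

### 3.4. Heat cannot concentrate

**Lemma 7.** *On $[2t_*,T]$ we have $Y\lesssim\lambda$.*

*Proof.* Fix $b\in[2t_*,T]$. Put

$$M=Y(b),\qquad y=Y+\lambda,\qquad \rho=S/y^2\ge0.$$

By (3.13), $-(1/y)'+\rho\le C$. So there is a constant $C_0\geq1$ such that

$$
\frac1{y(b-s)}+\int_{b-s}^b\rho\,dt\le C_0s\qquad\text{whenever } M^{-1}\le s\le t_* . \tag{3.14}
$$

Let $s_0=(2C_0\lambda)^{-1}$. For large $N$, $s_0\le\min(t_*,N^{-1/2})$, so Lemma 4(a) applies on $[b-s_0,b]$.

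Let $M^{-1}\le s\le s_0$. At time $b-s$, (3.14) gives $y\ge(C_0s)^{-1}\ge2\lambda$. Hence $Y\ge y/2\gtrsim1/s$, and (3.11) gives $Z^2\lesssim\rho Y^4$. Now (3.3) with $\gamma=1/6$ reads

$$Y\lesssim J+J^{1/2}(s\rho Y^4)^{1/6}.$$

It follows that

$$J(b-s)\gtrsim\min\{Y,\ Y^{2/3}s^{-1/3}\}\gtrsim\frac1s\qquad\text{whenever }\rho(b-s)\le4C_0 .$$

Consider an interval $[\sigma,2\sigma]\subset[M^{-1},s_0]$. By (3.14) and Chebyshev's inequality, $\rho(b-s)\le4C_0$ on at least half of it. Thus

$$\int_\sigma^{2\sigma}J(b-s)\,ds\gtrsim1 .$$

But $\int_0^{s_0}J(b-s)\,ds\lesssim1$ by (3.2). So only a bounded number of nonoverlapping intervals $[\sigma,2\sigma]$ fit into $[M^{-1},s_0]$. This means $Ms_0\lesssim1$. ∎

### 3.5. Proof of Proposition 3

Let $I_*=[T-t_*,T]\subset[2t_*,T]$. Lemma 7 and (3.13) give

$$
\int_{I_*}S\,dt\lesssim\lambda+\lambda\int_{I_*}Y\,dt. \tag{3.15}
$$

On $I_*$ we have $Y^2\lesssim\lambda Y\le S$, so $Z\lesssim S$ by (3.11). Hence (2.11) becomes

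$$
E'+2\|\nabla\theta\|^2+D\le CS+2N^{1/2}\|\nabla\theta\|. \tag{3.16}
$$

Young's inequality, (3.15) and Lemma 7 give a first bound:

$$\int_{I_*}D\,dt\lesssim N+\lambda^2\lesssim N^{1.1}.$$

We can therefore divide $I_*$ into $O(N^{0.4})$ intervals, each of length at most $N^{-0.4}$ and each with $\int D\,dt\le N^{0.7}$. By Lemma 7, each of them satisfies hypothesis (b) of Lemma 4.

On each interval we use (3.3) with $\gamma=1/200$, together with $Z\le\|\theta\|_\infty Y\lesssim N^2$. This gives $Y\lesssim N^{0.02}(1+J)$. Integrating, applying (3.2) and summing over the intervals, we obtain

$$\int_{I_*}Y\,dt\lesssim N^{0.42}.$$

Now (3.15) and (3.12) improve to

$$
\int_{I_*}S\,dt\lesssim N^{0.97},\qquad\int_{I_*}\|\nabla\theta\|^2dt\lesssim N^{0.98}. \tag{3.17}
$$

Integrating (3.16) from $t\in I_*$ to $T$ gives

$$\big(N-E(t)\big)+\int_t^TD\,ds\lesssim N^{0.99}.$$

Both terms on the left are nonnegative. Hence

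$$
E\ge N/2\ \text{ on }I_*,\qquad\int_{I_*}D\,dt\lesssim N^{0.99}. \tag{3.18}
$$

By (3.1), $\theta\ge N^{-0.005}$ for large $N$. Thus $\int_{I_*}\|q\|^2dt\lesssim N^{0.995}$.

Finally, (2.6) gives

$$\|\nabla p\|^2=\|q\|^2+\int\nabla p\cdot\nabla\theta-\frac d{dt}\int pq .$$

Since $|\int pq|\lesssim N^{1/2}$, this identity and (3.17) imply $\int_{I_*}\|\nabla p\|^2dt\lesssim N^{0.995}$. As $E\lesssim\|q\|^2+\|\nabla p\|^2+Y$, we conclude from (3.18) that

$$\tfrac12t_*N\le\int_{I_*}E\,dt\lesssim N^{0.995}.$$

This is impossible for large $N$. ∎

## 4. Proof of Theorem A

**Global existence and uniform bounds.** By Proposition 3, $\|q\|+\|\nabla p\|\lesssim1$. Hence $\|\phi\|_\infty\lesssim1$, and Lemma 2 gives $c\le\theta\le C$.

Thus $\theta q$ is bounded in $L^2$. Linear parabolic estimates bound $\theta$ in $H^1$ uniformly in time, and in $L^2_tH^2$ on bounded time intervals. The wave estimate then bounds $(u,u_t)$ in $X_2\times X_1$ on bounded time intervals. By Lemma 1, $T_{\max}=\infty$.

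Since $\Pi u=\nabla\Delta^{-1}p$ and $\Pi u_t=\nabla\Delta^{-1}q$, elliptic regularity gives assertion 1.

**Exponential convergence.** Define

$$\mathcal H=\int\Big(\theta-\theta_\infty-\theta_\infty\log\frac\theta{\theta_\infty}+\frac{|v|^2+p^2}2\Big),\qquad\mathcal M=\int(4\tau+p)\phi .$$

By (2.7), $\mathcal H'=-\theta_\infty\|\nabla\tau\|^2$. Since $c\le\theta\le C$ and $\bar\phi=0$,

$$\mathcal H\simeq\|\theta-\theta_\infty\|^2+\|v\|^2+\|p\|^2,\qquad|\mathcal M|\lesssim\mathcal H,\qquad\|\theta-\bar\theta\|+\|\tau-\bar\tau\|\lesssim\|\nabla\tau\| .$$

Also $2|\Omega|(\theta_\infty-\bar\theta)=\|v\|^2+\|p\|^2\lesssim1$. Therefore

$$\mathcal H\lesssim\|\nabla\tau\|^2+\|v\|^2+\|p\|^2.$$

From (2.6),

$$
\begin{aligned}
\frac d{dt}\int\tau\phi&=\|v\|^2-\int\nabla\tau\cdot v+\int\phi|\nabla\tau|^2+\int(\tau-\bar\tau)(p-\theta+\bar\theta),\\
\frac d{dt}\int p\phi&=-\|v\|^2+\|p\|^2-\int p(\theta-\bar\theta).
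\end{aligned}
$$

Since $\phi$ is bounded, Young's inequality gives

$$\mathcal M'\ge\|v\|^2+\tfrac12\|p\|^2-C\|\nabla\tau\|^2.$$

For small fixed $\eta>0$, the functional $\mathcal H-\eta\mathcal M$ is comparable to $\mathcal H$ and satisfies

$$(\mathcal H-\eta\mathcal M)'\le-c(\mathcal H-\eta\mathcal M).$$

This proves assertion 2.

**Smoothness on the torus.** The construction in Lemma 1 also works for $(u,u_t,\theta)\in H^{k+2}\times H^{k+1}\times H^{k+1}$, for every integer $k\ge1$. Let $E_k$ be the squared norm in this space. The linear energy estimates give

$$E_k'+c\|\theta\|_{H^{k+2}}^2\lesssim_k E_k+\|\theta q\|_{H^k}^2 .$$

By the Leibniz rule and (2.2),

$$\|\theta q\|_{H^k}^2\lesssim_k\|\theta\|_\infty^2\|q\|_{H^k}^2+\|\theta\|_{H^k}\|\theta\|_{H^{k+2}}\|q\|_{H^{k-1}}^2 .$$

If $E_{k-1}$ is bounded on bounded time intervals, then so is $E_k$, by Young's and Gronwall's inequalities. Induction gives smoothness in space, and the equations give smoothness in time. ∎

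**Remark.** The same proof applies with the Lamé operator $a\nabla\operatorname{div}-b\operatorname{curl}\operatorname{curl}$, $a,b>0$, in place of the vector Laplacian. A rescaling makes $a=1$, and $b$ does not appear in (2.6).

## 5. Proof of Theorem B

This section is independent of Sections 2–4. Here $\varepsilon\in(0,1]$ is an approximation parameter. Constants may depend on $T$, but not on the approximation parameters.

### Step 1. Approximate solutions

We use the half-Galerkin scheme of [CMT], with a heat sink as in [FN].

Let $V_n\subset C_c^\infty(\Omega)^d$ be increasing finite-dimensional spaces whose union is dense in $H_0^1$. Choose $u_0^n,u_1^n\in V_n$ converging to $u_0$ in $H^1$ and to $u_1$ in $L^2$, respectively. Put $\theta_0^n=\min\{n,\max\{\theta_0,1/n\}\}$. Then $\theta_0^n\to\theta_0$ and $\log\theta_0^n\to\log\theta_0$ in $L^1$.

With these data, we seek $u(t)\in V_n$ and $\theta$ satisfying

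$$
\int\big(u_{tt}\cdot w+\nabla u:\nabla w-\theta\operatorname{div}w\big)=0\quad(w\in V_n),\qquad\theta_t-\Delta\theta=-\theta\operatorname{div}u_t-\varepsilon\theta^2, \tag{5.1}
$$

with the Neumann condition for $\theta$ in weak form.

The Neumann heat semigroup is a contraction on $L^\infty$, so Picard iteration gives a local solution with bounded $\theta$. Comparison with spatially constant functions keeps $\theta$ between positive constants on any bounded time interval on which $\operatorname{div}u_t$ is bounded. The energy identity is

$$
\frac d{dt}\int\big(\theta+\tfrac12|u_t|^2+\tfrac12|\nabla u|^2\big)+\varepsilon\int\theta^2=0. \tag{5.2}
$$

Since $V_n$ is finite-dimensional, (5.2) bounds $\|\operatorname{div}u_t\|_\infty$ for each $n$. So the solution is global.

The function $\tau=\log\theta$ satisfies, in weak Neumann form,

$$
\tau_t=\Delta\tau+|\nabla\tau|^2-\operatorname{div}u_t-\varepsilon\theta. \tag{5.3}
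$$

Integrating (5.2) and (5.3), and using $\tau_+\le\theta$, gives

$$
\sup_{t\le T}\big(\|u\|_{H^1}+\|u_t\|_2+\|\theta\|_1+\|\tau\|_1\big)+\|\tau\|_{L^2_tH^1}+\varepsilon\|\theta\|_{L^2(Q)}^2\lesssim1. \tag{5.4}
$$

By (5.3), $\tau_t$ is bounded in $L^1_tH^{-3}$. The Aubin–Lions–Simon lemma [S, Corollary 4] shows that the functions $\tau$, for all $n$ and $\varepsilon$, lie in a single compact set $\mathcal K\subset L^2(Q)$.

Fix $\varepsilon$ and let $n\to\infty$ along a subsequence. The temperatures converge almost everywhere and are bounded in $L^2(Q)$, so they converge in $L^1(Q)$. By weak compactness and lower semicontinuity, the limit $(u^\varepsilon,\theta^\varepsilon)$ satisfies (1.3), (1.5) and (5.4). It also satisfies (1.4) with the extra term $-\varepsilon\theta\zeta$ in the integrand. Finally, $\log\theta^\varepsilon\in\mathcal K$.

### Step 2. Higher integrability, uniformly in $\varepsilon$

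We omit the superscript $\varepsilon$. Fix an open set $O\Subset\Omega$ and a function $0\le\eta\in C_c^\infty((0,T)\times O)$. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\overline O$. Constants may now depend on these choices.

Let $\Gamma$ be the fundamental solution of $\Delta$ on $\mathbb R^d$. Summing over repeated indices, define the local velocity potential

$$\phi=\partial_j\Gamma*(\chi\,\partial_tu_j).$$

The momentum equation gives

$$\partial_t(\chi\,\partial_tu_j)=\partial_k(\chi\,\partial_ku_j)-\partial_j(\chi\theta)+\big(\theta\,\partial_j\chi-\nabla\chi\cdot\nabla u_j\big).$$

The operators $\partial_j\partial_k\Gamma*$ are bounded on $L^2$. The last bracket is bounded in $L^\infty_tL^1$, and its support has positive distance from $O$. Hence, on $(0,T)\times O$,

$$
\phi_t=F-\theta,\qquad\|F\|_{L^\infty_tL^2(O)}+\|\phi\|_{L^\infty_tH^1(O)}\lesssim1. \tag{5.5}
$$

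For fixed $\varepsilon$ we have $\theta\in L^2(Q)$, so $\phi\in H^1((0,T)\times O)$.

Discarding the nonnegative production term in the entropy inequality gives

$$
\int_Q\tau\zeta_t\le\int_Q\big((\nabla\tau-u_t)\cdot\nabla\zeta+\varepsilon\theta\zeta\big)\qquad(0\le\zeta\in C_c^\infty(Q)). \tag{5.6}
$$

All coefficients here lie in $L^2(Q)$. By mollification, (5.6) holds for every nonnegative, compactly supported $\zeta\in H^1(Q)$. We take

$$\zeta=\eta\,h(\phi),\qquad h(s)=\frac\pi2-\arctan s\in(0,\pi).$$

By (5.5),

$$\zeta_t=\eta_th(\phi)+\eta\,\frac{\theta-F}{1+\phi^2},\qquad\|\zeta\|_\infty+\|\nabla\zeta\|_{L^2(Q)}\lesssim1 .$$

Therefore (5.6), (5.4) and (5.5) give

$$\int_Q\frac{\eta\,\theta\tau}{1+\phi^2}\le\int_Q\Big(\frac{\eta\tau F}{1+\phi^2}-\tau\eta_th(\phi)+(\nabla\tau-u_t)\cdot\nabla\zeta+\varepsilon\theta\zeta\Big)\le C .$$

Since $\theta\log\theta\ge-1/e$, it follows that

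$$
\int_Q\frac{\eta\,\theta\log_+\theta}{1+\phi^2}\lesssim1. \tag{5.7}
$$

Next, multiplying the equation in (5.5) by $\eta|\phi|$ gives

$$
\int_Q\eta\,\theta|\phi|=\int_Q\big(\eta F|\phi|+\tfrac12\eta_t\,\phi|\phi|\big)\le C. \tag{5.8}
$$

By Hölder's inequality, (5.7) and (5.8),

$$
\int_Q\eta\,\theta(\log_+\theta)^{1/3}\le\Big(\int_Q\frac{\eta\,\theta\log_+\theta}{1+\phi^2}\Big)^{1/3}\Big(\int_Q\eta\,\theta\sqrt{1+\phi^2}\Big)^{2/3}\lesssim1. \tag{5.9}
$$

### Step 3. Passage to the limit

By (5.9), the family $\{\theta^\varepsilon\}$ is uniformly integrable on compact subsets of $Q$. It remains to exclude concentration at $\partial Q$.

By (5.4), a time strip of length $s$ carries mass $O(s)$. For the lateral boundary, put $W^\varepsilon=\int_0^T\theta^\varepsilon dt\in L^2(\Omega)$. Integrating the momentum equation in time shows that $\nabla W^\varepsilon$ is bounded in $H^{-1}$. On a bounded Lipschitz domain, Nečas' inequality [BoF, Chapter IV] states that

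$$\|W-\overline W\|_2\lesssim\|\nabla W\|_{H^{-1}}.$$

Hence $\|W^\varepsilon\|_2\lesssim1$. With a constant independent of $O$, we get

$$\int_0^T\!\!\int_{\Omega\setminus O}\theta^\varepsilon\lesssim|\Omega\setminus O|^{1/2}.$$

Thus $\{\theta^\varepsilon\}$ is uniformly integrable on all of $Q$.

Since $\log\theta^\varepsilon\in\mathcal K$, along a sequence $\varepsilon\to0$ it converges in $L^2(Q)$ and almost everywhere to some $\tau$. By Vitali's theorem,

$$\theta^\varepsilon\to\theta:=e^\tau\qquad\text{strongly in }L^1(Q).$$

Also $\varepsilon\theta^\varepsilon\to0$ in $L^1(Q)$. The weak convergences provided by (5.4), together with lower semicontinuity, give (1.3)–(1.5), the stated regularity and $u(0)=u_0$. Finally, (5.9) passes to the limit by Fatou's lemma. ∎
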